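# A sphere theorem for hypersurfaces of low entropy in all dimensions

Claude

*Autonomous unpublished manuscript*

**Abstract.** We prove that, in every dimension, a closed connected hypersurface in $\mathbb R^{n+1}$ whose entropy is at most that of the cylinder $S^{n-1}\times\mathbb R$ is smoothly isotopic to the round sphere. This was known for $n\le5$, and in higher dimensions only under unproved hypotheses on self-shrinkers. We also find the sharp entropy bound for each nontrivial homology group. For $n\ge5$ we show that entropy at most $\sqrt{2\pi/e}$ implies the existence of a metric of positive scalar curvature. The proof does not classify low-entropy singularities. It rests on a Liouville theorem for ancient mean curvature flows that are noncollapsed relative to a positive Jacobi field.

## 1. Introduction

The Colding–Minicozzi entropy [CM] of a hypersurface $N^m\subset\mathbb R^{m+1}$ is
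$$\lambda(N)=\sup_{y,\ \tau>0}F_{y,\tau}(N),\qquad F_{y,\tau}(N)=(4\pi\tau)^{-m/2}\int_Ne^{-|x-y|^2/4\tau}.$$
Put $\lambda_j=\lambda(S^j)=\lambda(S^j\times\mathbb R^{m-j})$. By Stone [St],
$$2>\lambda_1=\sqrt{2\pi/e}>\lambda_2>\lambda_3>\dots>\sqrt2 .$$
Throughout, $M^n\subset\mathbb R^{n+1}$ is a smooth, closed, connected, embedded hypersurface, and $n\ge2$.

### Previous results

The inequality $\lambda(M)\ge\lambda_n$ was conjectured by Colding–Ilmanen–Minicozzi–White [CIMW]. It was proved by Bernstein–Wang [BW1] for $n\le6$ and by Zhu [Z] in general. The next question is whether $\lambda(M)\le\lambda_{n-1}$ forces $M$ to be an unknotted sphere.

- For $n=2,3$ this was proved by Bernstein–Wang [BW2, BW3, BW4]. Chodosh–Choi–Mantoulidis–Schulze gave an independent proof of the isotopy statement; see [CCMS].
- For $n=4,5$ it was proved by Chodosh–Mantoulidis–Schulze [CMS]. Using the surgery of Daniels-Holgate [DH], they also treat $\lambda(M)\le\lambda_{n-2}$ for $n\le5$.
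- For $n\ge6$ the results of [BW4, CCMS, CMS] are conditional. They assume that certain minimal cones and certain self-shrinkers of low entropy do not exist. The recently announced proof of the Solomon–Yau conjecture [O] bears on the hypothesis about cones. To my knowledge, the hypotheses about shrinkers remain open.
- In all dimensions there are results for special hypersurfaces. Bao [Ba] treated mean convex $M$. Hershkovits–White [HW] proved that a closed *self-shrinker* with nontrivial $i$-th homology has entropy at least $\lambda_i$.

### New results

**Theorem A.** *If $\lambda(M)\le\lambda_{n-1}$, then $M$ bounds a smooth ball and is smoothly isotopic to the round sphere.*

This is new for all $n\ge6$. Our proof covers $n\ge5$; for $n\le4$ we quote the results above.

**Theorem B.**

*(a) If $1\le i\le n-1$ and $H_i(M;\mathcal L)\ne0$ for some constant or local coefficient system $\mathcal L$, then $\lambda(M)>\lambda_{\max\{i,n-i\}}$.*

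*(b) If $n\ge5$ and $\lambda(M)\le\lambda_{n-2}$, then $M$ is homeomorphic to $S^n$ or to a connected sum of copies of $S^{n-1}\times S^1$.*

*(c) If $\lambda(M)\le\lambda_1$, then $M$ is not aspherical. If also $n\ge5$, then $M$ admits a metric of positive scalar curvature.*

None of the constants in Theorems A and B can be increased (Section 6). In particular, the infimum of the entropy of embedded $n$-tori in $\mathbb R^{n+1}$ is $\sqrt{2\pi/e}$ for every $n$.

Both theorems follow from a structure theorem. We identify $M$ with $M\times\{0\}$.

**Theorem C.** *Let $1\le k\le n-1$ and $\lambda(M)<\lambda_k$. There are compact sets $M\subset W\subset S_1\subset S_2\subset\mathbb R^{n+1}\times[0,\infty)$ such that:*

1. *$W$ is a smooth, stably parallelizable $(n+1)$-manifold with $\partial W=M$;*
2. *$S_1$ is homotopy equivalent to a finite CW complex of dimension at most $n-k-1$;*
3. *up to homotopy, $S_2$ is obtained from $M$ by attaching cells of dimension at least $k+2$.*

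### Method

The starting point is the paper of Lin and Sun [LS]. They push a closed self-shrinker inward or outward. The rescaled mean curvature of the resulting flow has a sign and solves the linearized equation. They show that Andrews' noncollapsing [A] is preserved *relative to this function*, although the flow is not mean convex. The singularities are cylinders, and the direction of the push determines the side from which they collapse.

We carry this over to an arbitrary $M$. Let $u$ be the Evans–Spruck regularization [ES] of a level set function for $M$. Its graph is noncollapsed relative to the Jacobi field of vertical translation. The inward and outward pushes become slightly tilted level sets $\{u=a\pm\varepsilon t\}$. The critical points that matter for their topology have $|u_t|\ge\varepsilon$. We prove that these are modeled on mean convex flows with cylindrical blow-down, and that the sign of $u_t$ gives the side of the collapse. All other critical points can be ignored.

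Noncollapsing relative to a general positive solution of the linearized flow appears in Andrews–Langford–McCoy [ALM]. Lemma 2.1 is a two-sided form of Brendle's evolution inequality for the inscribed radius [Br]. The link between topological change and the type of cylinder is due to White [W3] in the mean convex case. The new ingredients are the use of Lemma 2.1 in Huisken's monotonicity formula, the resulting Liouville theorem (Theorem 3.1), and the tilted level sets.

## 2. The logarithm of the ball curvature

A *flow* is a smooth family of proper embeddings $X(\cdot,t):N\to\mathbb R^{m+1}$ of a connected $m$-manifold, with images $N_t$, such that $\partial_tX=H\nu$. We require $|A|$ and $\lambda(N_t)$ to be bounded on compact time intervals. Our signs are $A_{ij}=\langle\partial_i\partial_jX,\nu\rangle$ and $H=\operatorname{tr}A$.

With $\square=\partial_t-\Delta$, we have
$$\square X=0,\qquad\square\nu=|A|^2\nu,\qquad(\nabla_t-\Delta)A=|A|^2A,\tag{2.1}$$
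where $\nabla_t$ is the time derivative in an evolving orthonormal frame. A *Jacobi field* is a solution of $\square\psi=|A|^2\psi$. Examples are $H$ and $\langle\nu,e\rangle$ for a fixed vector $e$.

We use Huisken's monotonicity formula [H, EH1] in the following form. Let
$$\rho_{y,t_0}(x,t)=(4\pi(t_0-t))^{-m/2}e^{-|x-y|^2/4(t_0-t)}.$$
Suppose $g\ge0$ is bounded and locally Lipschitz, and $\square g\le-h\le0$ in distributions. Then for $t_1<t_2<t_0$,
$$\int_{N_{t_2}}g\,\rho_{y,t_0}+\int_{t_1}^{t_2}\!\!\int_{N_t}h\,\rho_{y,t_0}\le\int_{N_{t_1}}g\,\rho_{y,t_0}.\tag{2.2}$$
To see this, test against $\rho_{y,t_0}$ times a spatial cutoff and use $(\partial_t+\Delta-H^2)\rho_{y,t_0}\le0$. The cutoff errors tend to zero because $H$ is bounded and the area growth is polynomial. If $y\in N_{t_0}$, letting $t_2\uparrow t_0$ gives
$$g(y,t_0)\le\int_{N_{t_1}}g\,\rho_{y,t_0}.\tag{2.3}$$

The *two-sided ball curvature* at $x\in N_t$ is
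$$\kappa(x,t)=\sup_{y\in N_t\setminus\{x\}}\frac{2|\langle y-x,\nu(x,t)\rangle|}{|y-x|^2}.$$
Thus $1/\kappa$ is the largest $r$ for which both open balls $B_r(x\pm r\nu)$ miss $N_t$. The principal curvatures satisfy $|a_i|\le\kappa$.

If $\kappa$ vanishes at a point of $N_t$, then $N_t$ is a hyperplane. By comparison with spheres, so is every later slice. We call a flow *nonflat* if no slice is a hyperplane.

**Lemma 2.1.** *On a nonflat flow, $\kappa$ is locally Lipschitz and locally semiconvex in space-time, and*
$$\square\log\kappa\le|A|^2\quad\text{almost everywhere.}$$

*Proof.* For $x\ne y$ in $N$, put $d=X(y,t)-X(x,t)$ and $Z=2\langle d,\nu(x,t)\rangle/|d|^2$. Near a given $(x_0,t_0)$, the function $\kappa$ has a positive lower bound, by lower semicontinuity. Since $|Z|\le2/|d|$, only points $y$ in a compact set matter.

For $y$ near $x$, write $y=x+s\omega$ in a chart, with $|\omega|=1$. The numerator and denominator of $Z$ are $s^2$ times smooth functions. So $Z$ extends smoothly to $s=0$, where it equals the normal curvature in the direction $\omega$.

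Hence $\kappa$ is locally the maximum of a compact family of smooth functions $\pm Z$ with uniform $C^2$ bounds. This gives the stated regularity. It also shows that the supremum is attained at some $y\ne x$ or by a principal curvature.

By Alexandrov's theorem, it suffices to prove $\square\log K\le|A|^2$ at an interior point $(x_0,t_0)$ where a smooth function $K\ge\kappa$ touches $\kappa$. Let $e_i$ be orthonormal principal directions there. After possibly reversing $\nu$, there are two cases.

*Case 1: $K=Z(x_0,y_0,t_0)$ for some $y_0\ne x_0$.* Put $r=1/K$ and $b=\langle d,\nu(x,t)\rangle$. The function
$$Q(x,y,t)=\tfrac12|d|^2-r(x,t)\,b$$
is nonnegative near $(x_0,y_0,t_0)$ and vanishes at that point. We compute there, writing $d_i=\langle d,e_i\rangle$ and $r_i=\nabla_ir$. Note that $b=|d|^2/2r>0$ and $\partial_{x_i}b=-a_id_i$. The condition $\partial_{x_i}Q=0$ reads
$$b\,r_i=-(1-ra_i)d_i.\tag{2.4}$$

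The condition $\nabla_yQ=0$ says that $\nu-d/r$ is normal to $N_{t_0}$ at $y_0$. This vector is the reflection of $\nu$ in $d^\perp$. Therefore the vectors $e_i'=e_i-2d_i\,d/|d|^2$ form an orthonormal tangent frame at $y_0$. Use normal coordinates at $x_0$ and $y_0$ with frames $e_i$ and $e_i'$. By (2.1),
$$(\partial_t-\Delta_x-\Delta_y)\tfrac12|d|^2=-2m,\qquad(\partial_t-\Delta_x-\Delta_y)b=|A|^2b-2H.$$
Hence
$$(\partial_t-\Delta_x-\Delta_y)Q=-2m+2rH-b(\square r+|A|^2r)-2\sum_i a_ir_id_i .$$
Using (2.4), for each $i$ we have
$$\partial_{x_i}\partial_{y_i}Q=\langle-(1-ra_i)e_i-r_i\nu,\ e_i'\rangle=-(1-ra_i).$$
At the minimum it follows that
$$0\ge\partial_tQ-\sum_i(\partial_{x_i}+\partial_{y_i})^2Q=-b(\square r+|A|^2r)-2\sum_i a_ir_id_i .$$
Since $\square\log r=\square r/r+|\nabla r|^2/r^2$, another use of (2.4) gives
$$\square\log r+|A|^2\ \ge\ \frac1{r^2b^2}\sum_i\big[2ra_i(1-ra_i)+(1-ra_i)^2\big]d_i^2=\frac1{r^2b^2}\sum_i(1-r^2a_i^2)\,d_i^2 .$$
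The right side is nonnegative because $|a_i|\le1/r$.

*Case 2: $K=a_1$.* The tensor $P=K\,\mathrm{Id}-A$ satisfies $0\le P\le2K\,\mathrm{Id}$ nearby, and $Pe_1=0$ at the point. For any vector field $\xi$ extending $e_1$, the function $q=P(\xi,\xi)$ has a zero minimum there. Hence $\nabla_iK=\nabla_iA_{11}$.

Along the geodesic $\gamma$ with $\gamma'(0)=e_1$,
$$Z(x_0,\gamma(s),t_0)=a_1+\tfrac s3\nabla_1A_{11}+O(s^2).$$
This is at most $a_1$ for both signs of $s$, so $\nabla_1K=\nabla_1A_{11}=0$. The Codazzi equations now give $(\nabla_1P)(e_1,e_i)=-\nabla_iK$ for every $i$.

Choose $\xi$ with $\nabla_1\xi=\nabla K/2K$ and $\nabla_i\xi=0$ for $i>1$. Terms containing $\Delta\xi$ or $\nabla_t\xi$ vanish because $Pe_1=0$. Thus
$$0\ge\square q=\square K-|A|^2K-4(\nabla_1P)(e_1,\nabla_1\xi)-2P(\nabla_1\xi,\nabla_1\xi)\ge\square K-|A|^2K+\frac{|\nabla K|^2}K .$$
Dividing by $K$ finishes the proof. ∎

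A positive Jacobi field satisfies $\square\log\psi=|A|^2+|\nabla\log\psi|^2$. So $\log(\kappa/\psi)$ is a subsolution of the heat equation, with no drift term.

**Corollary 2.2.** *Let $\psi>0$ be a Jacobi field on a nonflat flow, and let $g=\kappa/\psi$. For every $p\ge1$,*
$$\square g^p\le-g^p\big(p|\nabla\log\psi|^2+p^2|\nabla\log g|^2\big)\quad\text{in distributions.}\tag{2.5}$$

*Proof.* The inequality holds almost everywhere, since $\square\log g\le-|\nabla\log\psi|^2$. The function $g^p$ is locally Lipschitz and semiconvex. So the singular part of $\Delta g^p$ is a nonnegative measure. ∎

## 3. A Liouville theorem

**Theorem 3.1.** *Let $(N_t)_{t<t_*}$ be a nonflat ancient flow in $\mathbb R^{m+1}$ with $\lambda(N_t)\le\Lambda<2$. Suppose that $\kappa\le\varphi$ for some Jacobi field $\varphi$. Then there is $j\in\{1,\dots,m\}$ with $\lambda_j\le\Lambda$ such that, for one of the two choices of $\nu$,*
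$$H\ge j\kappa\quad\text{everywhere.}$$
*If moreover $\varphi=\langle\nu,e\rangle$ for a fixed vector $e$, then at every point at least $j+1$ principal curvatures are positive.*

*Proof.* We may assume that $t_*>0$ and $0\in N_0$. Write $\rho=\rho_{0,0}$.

**Step 1: the blow-down.** Let $r_i\to\infty$ and $N^i_t=r_i^{-1}N_{r_i^2t}$. By the compactness theorem for Brakke flows and the monotonicity formula [I, W1], a subsequence converges for every $t<0$ to $\sqrt{-t}\,V$. Here $V$ is an integral varifold satisfying $\vec H+x^\perp/2=0$, with entropy at most $\Lambda$. Put
$$\Sigma=\operatorname{spt}V,\qquad\Sigma_t=\sqrt{-t}\,\Sigma,\qquad\Theta=F_{0,1}(V).$$
The uniform area bounds give $\int_{N^i_t}\rho\to\Theta$.

All densities of $V$ are less than $2$. The constancy theorem and Allard's theorem [Si] therefore give:

$(*)$ *If a tangent cone of $V$ at $x\in\Sigma$ is supported in a hyperplane, then $V$ is smooth with multiplicity one near $x$.*

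In particular, almost every point is regular. By White's local regularity theorem [W2], the flows converge smoothly, with multiplicity one, near regular points.

The set $\Sigma$ is not contained in a hyperplane. Otherwise $\Theta=1$. The monotonicity formula would then make $N_t$ self-similar about the smooth point $(0,0)$, and hence flat.

At regular points of $\Sigma_t$, define $\kappa^\infty>0$ by the same formula as $\kappa$, taking the supremum over all of $\Sigma_t$. We claim that the ball curvatures $\kappa^i$ of $N^i_t$ converge to $\kappa^\infty$ locally uniformly on the regular set in space-time.

The lower bound holds because regular points are dense. For the upper bound, take almost maximizing points $y_i$ and pass to a subsequence. If they diverge, the quotient tends to zero. If they converge to the base point, it tends to the absolute value of a normal curvature. Otherwise they converge to another point, which lies on the limit flow by upper semicontinuity of the Gaussian density. In each case the limit is at most $\kappa^\infty$.

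**Step 2: an integral estimate.** Call a positive Jacobi field $\psi$ *admissible* if $g=\kappa/\psi$ is bounded. Put $\psi^i(x,t)=r_i\psi(r_ix,r_i^2t)$ and $g^i=\kappa^i/\psi^i$, so that $g^i(x,t)=g(r_ix,r_i^2t)$.

By (2.2) and (2.5), $\int_{N_t}g\rho$ is nonincreasing in $t$. It is bounded, so it has a finite limit $I_\psi\ge g(0,0)>0$ as $t\to-\infty$. Hence $\int_{N^i_t}g^i\rho\to I_\psi$ for each $t<0$. Also, for every compact interval $J\subset(-\infty,0)$,
$$\int_J\int_{N^i_t}g^i\big(|\nabla\log\psi^i|^2+|\nabla\log g^i|^2\big)\rho\ \longrightarrow\ 0.\tag{3.1}$$
After passing to a subsequence, the inner integral tends to zero for almost every $t<0$. Call such times *good*.

**Step 3: $\Sigma$ is smooth and connected, and $\kappa^\infty$ is constant on it.** Take $\psi=\varphi$, write $f^i=\kappa^i/\varphi^i\le1$, and fix a good time $t$. On the regular part of $\Sigma_t$ we have $\nabla\sqrt{f^i}\to0$ in $L^2_{\rm loc}$. So a subsequence of $\sqrt{f^i}$ converges in $L^2_{\rm loc}$ to a locally constant function.

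The singular set has measure zero, the total Gaussian areas converge, and $\int f^i\rho\to I_\varphi>0$. Therefore the limit is positive on some component $R$ of the regular part.

Since $\log\kappa^i=\log f^i+\log\varphi^i$, we also have $\sqrt{f^i}\,\nabla\log\kappa^i\to0$ in $L^2_{\rm loc}(R)$. The functions $\log\kappa^i$ are locally uniformly bounded on $R$. Hence
$$\nabla\big(\sqrt{f^i}\,\log\kappa^i\big)\to0\quad\text{in }L^2_{\rm loc}(R).$$
It follows that $\kappa^\infty$ is constant on $R$.

Thus each point of $R$ is touched by two opposite open balls of a fixed radius that miss $\Sigma_t$. By taking limits, the same holds at each point of $\overline R$. The tangent cones at such a point lie in a hyperplane, so the point is regular by $(*)$. Therefore $R$ is both open and closed in $\Sigma_t$.

By the monotonicity formula, a nonzero integral self-shrinking varifold of finite entropy has Gaussian area at least $1$. If $R\ne\Sigma_t$, we could split $V$ into two such varifolds, contradicting $\Theta<2$.

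So $\Sigma$ is smooth and connected, and $\kappa^\infty=\kappa_0/\sqrt{-t}$ for a constant $\kappa_0>0$. The flows converge smoothly on compact subsets of $\{t<0\}$.

**Step 4: the supremum of $g$ is its value on the blow-down.** Let $\psi$ be admissible and put $c_\psi=I_\psi/\Theta$. At each good time, the Poincaré inequality on the connected hypersurface $\Sigma_t$ shows that every subsequential limit of $g^i$ is constant. The constant is $c_\psi$, since $\int g^i\rho\to I_\psi$. By dominated convergence, $g^i\to c_\psi$ also in $L^1_{\rm loc}$ of space-time.

Fix a point $(y,t_0)$ of the original flow and a good time $t$. By (2.3) and (2.5),
$$g(y,t_0)^p\le\int_{N^i_t}(g^i)^p\,\rho_{y/r_i,\,t_0/r_i^2}\ \longrightarrow\ c_\psi^{\,p}\,\Theta .$$
Taking $p$-th roots and letting $p\to\infty$ gives
$$\kappa\le c_\psi\,\psi\quad\text{everywhere.}\tag{3.2}$$

**Step 5: $\Sigma$ is a cylinder.** The functions $v^i=1/\varphi^i=f^i/\kappa^i$ converge in $L^1_{\rm loc}$ to $v=c_\varphi\sqrt{-t}/\kappa_0$. They satisfy
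$$\square v^i=-|A|^2v^i-\frac2{\kappa^i}\,f^i|\nabla\log\varphi^i|^2 .$$
The last term tends to zero in $L^1_{\rm loc}$ by (3.1). Hence $\square v=-|A|^2v$ on $\Sigma_t$, which says that $|A|^2=1/(-2t)$.

Substituting into $\square|A|^2=2|A|^4-2|\nabla A|^2$ gives $\nabla A=0$. A complete hypersurface with nonzero parallel second fundamental form is a round sphere or cylinder [La]. So, up to rotation,
$$\Sigma=S^j(\sqrt{2j})\times\mathbb R^{m-j},\qquad j\ge1,$$
and $\lambda_j\le\Lambda$. On this cylinder $|H|=j\kappa^\infty$. Pass to a subsequence and choose the sign of $\nu$ so that $H^i/\kappa^i\to j$.

**Step 6: the inequality $H\ge j\kappa$.** Let $\alpha=\max\{0,\sup(-H/\varphi)\}$, with the supremum over the whole flow. This is finite because $|H|\le m\kappa\le m\varphi$.

For $\beta>\alpha$, the Jacobi field $\psi=H+\beta\varphi\ge(\beta-\alpha)\varphi$ is admissible. Since $\psi^i/\kappa^i\ge H^i/\kappa^i\to j$, we have $c_\psi\le1/j$. Apply (3.2) and let $\beta\downarrow\alpha$ to get
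$$H+\alpha\varphi\ge j\kappa .$$
Suppose $\alpha>0$. Along a sequence of points where $-H/\varphi\to\alpha$, this inequality gives $\kappa/\varphi\to0$. That contradicts $|H|\le m\kappa$. Hence $\alpha=0$ and $H\ge j\kappa$.

**Step 7: the last assertion.** Let $\varphi=\langle\nu,e\rangle$. Suppose that at most $j$ principal curvatures are positive at some point. Then $H\le j\kappa$ there, so $g=\kappa/H$ attains its maximum $1/j$.

By (2.5) and the strong maximum principle for weak subsolutions, $g\equiv1/j$ at all earlier times. Then (2.5) gives $\nabla H=0$ at those times. On such a slice $H$ is a positive constant, and $\langle\nu,e\rangle\ge\kappa=H/j$.

The slice is complete, so its projection to $e^\perp$ is a covering map. It is therefore an entire graph of nonzero constant mean curvature. The divergence theorem gives $H|B_r|\le|\partial B_r|$ for all balls $B_r\subset e^\perp$. This is false for large $r$. ∎

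## 4. Critical points of the regularized level set function

Assume that $1\le k\le n-1$ and $\lambda(M)<\Lambda<\lambda_k$. Let $d_M$ be the signed distance to $M$, positive outside, and let $M^s=\{d_M=s\}$.

An $L$-bi-Lipschitz diffeomorphism of $\mathbb R^{n+1}$ changes entropy by a factor of at most $L^{2n}$. So $\lambda(M^s)\to\lambda(M)$ as $s\to0$. After dilating $M$, we may assume that $d_M$ is smooth on $\{|d_M|\le4\}$ and that $\lambda(M^s)\le\Lambda$ for $|s|\le4$.

Let $u_0=\chi(d_M)$, where $\chi$ is smooth, odd and nondecreasing, $\chi(s)=s$ for $|s|\le2$, and $\chi$ is constant for $s\ge3$. Put $C_0=\sup\|D^2u_0\|$.

Choose $T$ and then $R$ so large that $\{|d_M|\le4\}\subset B_R$ and
$$\sup_{|s|\le2}F_{x,\tau}(M^s)\le\tfrac12\quad\text{if }\tau=T,\text{ or if }|x|\ge R\text{ and }0<\tau\le T.\tag{4.1}$$

For $0<\sigma<1$, let $u=u^\sigma$ solve
$$u_t=\Delta u-\frac{D^2u(Du,Du)}{\sigma^2+|Du|^2},\qquad u(\cdot,0)=u_0 .$$
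Here $D$ is the spatial derivative. The solution is smooth on $\mathbb R^{n+1}\times[0,\infty)$. For fixed $\sigma$, its derivatives are bounded on compact time intervals [ES, EH1].

The graphs $N^\sigma_t$ of $u(\cdot,t)/\sigma$ form a flow in $\mathbb R^{n+2}$. It carries the positive Jacobi field
$$w=\langle\nu,e_{n+2}\rangle=\frac{\sigma}{\sqrt{\sigma^2+|Du|^2}}\le1 .$$

**Lemma 4.1.** *On $N^\sigma_t$ we have $\kappa\le C_0w/\sigma$ for all $t\ge0$.*

*Proof.* For the points $X,Y\in N^\sigma_t$ lying over $x,y$,
$$\langle Y-X,\nu(X)\rangle=\frac w\sigma\big(u(y)-u(x)-Du(x)\cdot(y-x)\big).$$
Hence $g=\sigma\kappa/w\le\sup\|D^2u(\cdot,t)\|$. So $g$ is bounded on compact time intervals, and $g\le C_0$ at $t=0$.

If $N^\sigma_t$ is a hyperplane, there is nothing to prove. Otherwise the flow is nonflat on $[0,t]$. Then (2.3) and (2.5) give $g^p\le C_0^p\,\lambda(N^\sigma_0)$. Let $p\to\infty$. ∎

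**Lemma 4.2.** *There is a function $\eta(\sigma)$, tending to zero as $\sigma\to0$, with the following property. If $P=(x,z)$ with $|z|\le3/(2\sigma)$, and $0<\tau\le T+1$, then*
$$F_{P,\tau}(N^\sigma_0)\le\sqrt{1+\sigma^2}\,\sup_{|s|\le2}F_{x,\tau}(M^s)+\eta(\sigma),\tag{4.2}$$
$$\int_{N^\sigma_0}w\,\rho_{P,\tau}\le\sigma\Lambda+\eta(\sigma).\tag{4.3}$$

*Proof.* On the part of $N^\sigma_0$ at heights $|z'|\le2/\sigma$, we have $|Du_0|=1$ and $w=\sigma/\sqrt{1+\sigma^2}$. By the coarea formula, this part contributes
$$\sqrt{1+\sigma^2}\int_{-2/\sigma}^{2/\sigma}(4\pi\tau)^{-1/2}e^{-(z'-z)^2/4\tau}\,F_{x,\tau}(M^{\sigma z'})\,dz'$$
to $F_{P,\tau}$.

On the rest, $|z'-z|\ge1/(2\sigma)$. Integrating over the base $\mathbb R^{n+1}$ bounds its contribution by
$$\eta(\sigma)=\big(1+\sigma^{-1}\sup|Du_0|\big)\exp\Big(-\frac1{16\sigma^2(T+1)}\Big).$$
Both estimates follow. ∎

**Proposition 4.3.** *Let $\varepsilon>0$. For all sufficiently small $\sigma$, the restriction of $u=u^\sigma$ to $\mathbb R^{n+1}\times[0,T]$ has these properties.*

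*(i) The set $\{|u|\le1\}$ is a compact subset of $B_R\times[0,T)$.*

*(ii) Suppose that $|u|\le1$ and $Du=0$ at a point. If $u_t\ge\varepsilon$ there, then $D^2u$ has at least $k+2$ positive eigenvalues. If $u_t\le-\varepsilon$, it has at least $k+2$ negative eigenvalues.*

*Proof.* Suppose $|u(x,t)|\le1$ and $t>0$, and put $P=(x,u(x,t)/\sigma)$. By (2.3) with $g=1$, we have $F_{P,t}(N^\sigma_0)\ge1$. Together with (4.1) and (4.2), this proves (i).

Suppose (ii) fails at points $(x_i,t_i)$ for a sequence $\sigma_i\to0$. Write $u_i=u^{\sigma_i}$, and let $P_i\in N^{\sigma_i}_{t_i}$ be the point over $x_i$. Then $w(P_i,t_i)=1$. Also $t_i>0$, since $Du_0\ne0$ on $\{|u_0|\le1\}$.

By Lemma 4.1, $|A|^2\le C_1/\sigma_i^2$ with $C_1=(n+1)C_0^2$. So $e^{-C_1t/\sigma_i^2}w$ is a bounded subsolution of the heat equation. By (2.3) and (4.3),
$$1\le e^{C_1t_i/\sigma_i^2}\big(\sigma_i\Lambda+\eta(\sigma_i)\big).$$
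Therefore $t_i/\sigma_i^2\to\infty$.

Consider the rescaled flows
$$\widehat N^i_s=\sigma_i^{-1}\big(N^{\sigma_i}_{t_i+\sigma_i^2s}-P_i\big),\qquad s\ge-t_i/\sigma_i^2 .$$
They satisfy $\kappa\le C_0w\le C_0$. So they have uniformly bounded curvature and embedded tubular neighborhoods of uniform size. By the interior estimates [EH2], a subsequence converges locally smoothly, with multiplicity one, to a properly embedded solution defined for all $s\in\mathbb R$.

Let $\widehat N_s$ be the component of the limit that passes through the origin at $s=0$. It satisfies $\kappa\le C_0\langle\nu,e_{n+2}\rangle$.

Fix $Y$, $\tau$ and $s$. Monotonicity and (4.2) give
$$F_{Y,\tau}(\widehat N^i_s)\le F_{P_i+\sigma_iY,\ t_i+\sigma_i^2(s+\tau)}(N_0^{\sigma_i})\le\Lambda+o(1).$$
Hence $\lambda(\widehat N_s)\le\Lambda$.

At the space-time origin, with the upward normal,
$$A=\lim D^2u_i(x_i,t_i),\qquad H=\lim\partial_tu_i(x_i,t_i),\qquad|H|\ge\varepsilon .$$
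So the limit is nonflat on $(-\infty,s_*)$ for some $s_*>0$, and Theorem 3.1 applies. Since $\lambda_j\le\Lambda<\lambda_k$, we have $j\ge k+1$.

Thus at least $k+2$ eigenvalues of $A$ are nonzero and have the sign of $H$. For large $i$, at least $k+2$ eigenvalues of $D^2u_i(x_i,t_i)$ then have the sign of $\partial_tu_i(x_i,t_i)$. This is a contradiction. ∎

## 5. Proof of Theorem C

Put $\varepsilon=1/(4T)$ and fix $u$ as in Proposition 4.3. From now on we use only properties (i) and (ii) and the initial values of $u$. Set
$$\ell_1(t)=\tfrac14+\varepsilon t,\qquad\ell_2(t)=1-\varepsilon t .$$
Then $0<\ell_1<\ell_2\le1$ on $[0,T]$.

**General position.** The set $\{|u|\le1,\ Du=0\}$ is a compact subset of $B_R\times(0,T)$. The $2$-jets that violate (ii) form a closed set. So (i) and (ii) survive $C^2$-small perturbations supported in $B_R\times(0,T)$.

By Thom's jet transversality theorem, we can make such a perturbation so that, for each $\ell\in\{0,\pm\ell_1,\pm\ell_2\}$,
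$$u=\ell(t)\ \text{ and }\ Du=0\quad\Longrightarrow\quad u_t\ne\ell'\ \text{ and }\ \det D^2u\ne0 .\tag{5.1}$$
Indeed, the excluded jets form a finite union of submanifolds of codimension at least $n+3$, while the domain has dimension $n+2$.

Inside $\mathbb R^{n+1}\times[0,T]$, define
$$W=\{u=0\},\qquad S_1=\{|u|\le\ell_1(t)\},\qquad S_2=\{|u|\le\ell_2(t)\}.$$
These sets are compact and nested, and they miss $\{t=T\}$. By (5.1), $W$ is a smooth two-sided hypersurface of $\mathbb R^{n+2}$ with boundary $M$. This proves assertion 1.

**Morse theory.** We use the basic theorem of Morse theory on manifolds with boundary [Bs, Lau]. Suppose a function $h$ on a compact region has nowhere vanishing gradient and restricts to a Morse function on the boundary. Then the homotopy type of the sublevel sets changes only at boundary critical points. A critical point of index $i$ attaches an $i$-cell if $\nabla h$ points into the region. It has no effect if $\nabla h$ points out.

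We apply this to $S=\{|u|\le\ell(t)\}$, where $\ell=\ell_1$ or $\ell_2$, with $h=\pm t$. The face $S\cap\{t=0\}$ is a level set of $h$ and meets the lateral boundary transversally.

Properties (i) and (ii) are symmetric under $u\mapsto-u$. So it suffices to examine the part $\{u=\ell(t)\}$ of the lateral boundary. The critical points of $t$ on it are the points where $Du=0$. Near such a point, the boundary is a graph $t=\theta(x)$, and at the point
$$D^2\theta=-\frac{D^2u}{u_t-\ell'} .$$
This is nondegenerate by (5.1). The vector $\partial_t$ points into $S$ exactly when $u_t<\ell'$.

*The region $S_1$.* Use $h=-t$, starting from the empty set at $t=T$. A critical point attaches a cell only if $u_t>\varepsilon$. There the Hessian of $-\theta$ is a positive multiple of $D^2u$. By (ii), its index is at most $(n+1)-(k+2)=n-k-1$. This proves assertion 2.

*The region $S_2$.* Use $h=t$, starting from $\{|d_M|\le1\}\times\{0\}$, which deformation retracts to $M$. A critical point attaches a cell only if $u_t<-\varepsilon$. There $D^2\theta$ is a positive multiple of $D^2u$. By (ii), its index is at least $k+2$. This proves assertion 3. ∎

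## 6. Proofs of Theorems A and B

Suppose that $\lambda(M)\le\lambda_k$, with $1\le k\le n-1$. After a small isotopy we may assume $\lambda(M)<\lambda_k$, as in [CCMS, §3]. Indeed, a short mean curvature flow strictly lowers the entropy unless $M$ is a translate and dilate of a self-shrinker. A closed self-shrinker is either round, with entropy $\lambda_n<\lambda_k$, or has small perturbations of lower entropy [CM, Theorem 0.12].

So Theorem C applies. The cells attached to form $S_2$ have dimension at least $k+2\ge3$. Hence the inclusion $M\to S_2$ induces isomorphisms on $\pi_i$ for $i\le k$. Every local system $\mathcal L$ on $M$ extends to $S_2$, and
$$H_i(M;\mathcal L)\cong H_i(S_2;\mathcal L)\quad\text{for }i\le k.$$
All these isomorphisms factor through $S_1$, which is homotopy equivalent to a complex of dimension at most $n-k-1$.

**Proof of Theorem A.** For $n\le4$, see [BW2, BW4, CMS]. Let $n\ge5$ and $k=n-1$. The components of $S_1$ are contractible, so $\pi_i(M)=0$ for $i\le n-1$. Thus $M$ is a homotopy sphere.

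Let $\Omega$ be the compact region bounded by $M$. Decompose $S^{n+1}$ along $M$. Van Kampen's theorem shows that $\Omega$ is simply connected, and the Mayer–Vietoris sequence shows that it is acyclic. So $\Omega$ is a contractible manifold of dimension at least $6$ with simply connected boundary.

By the $h$-cobordism theorem [Mi, §9], $\Omega$ is diffeomorphic to the closed ball. By the disc theorem [P], a smoothly embedded closed $(n+1)$-ball in $\mathbb R^{n+1}$ is ambiently isotopic to a round one. ∎

**Proof of Theorem B.** (a) Let $k=\max\{i,n-i\}$, so that $n-k\le i\le k$. If $\lambda(M)\le\lambda_k$, then $H_i(M;\mathcal L)$ injects into $H_i(S_1;\mathcal L)$, which is zero.

(b) Take $k=n-2$. Then $S_1$ is homotopy equivalent to a graph. So $\pi_1(M)$ embeds in a free group and is therefore free. Also $\pi_i(M)=0$ for $2\le i\le n-2$.

Now apply the theorem of Gadgil–Seshadri [GS, Theorem 1.3]. It states that a closed orientable smooth $n$-manifold, $n\ge5$, with free fundamental group and with $\pi_i=0$ for $2\le i\le n/2$, is homeomorphic to a connected sum of copies of $S^{n-1}\times S^1$. If $\pi_1(M)$ is trivial, then $M$ is a homotopy sphere and hence homeomorphic to $S^n$.

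(c) Take $k=1$ and let $\pi=\pi_1(M)=\pi_1(S_2)$. The classifying map $M\to B\pi$ extends to $S_2$, and hence to $W$. So the fundamental class of $M$ maps to zero in $H_n(B\pi)$, and $M$ is not aspherical.

The manifold $W$ is spin. With the induced spin structure on $M$, we get $[M\to B\pi]=0$ in $\Omega_n^{\rm Spin}(B\pi)$.

We use the bordism theorem for positive scalar curvature [GL2, RS]. It states that a closed connected spin manifold of dimension $n\ge5$ with fundamental group $\pi$ admits such a metric if its class in $\Omega^{\rm Spin}_n(B\pi)$ has a representative that does. The zero class is represented by $S^n$. ∎

**Sharpness.** Let $P^{n-k}\subset\mathbb R^{n+1}$ be a closed connected submanifold with trivial normal bundle. Let $M_r\cong P\times S^k$ be the boundary of its tube of small radius $r$. We claim that
$$\limsup_{r\to0}\lambda(M_r)\le\lambda_k.$$

We have $|M_r\cap B_s(y)|\le C\min\{s^n,r^ks^{n-k}\}$ for all $y$ and $s$. Take any sequences $r_i\to0$, $y_i$ and $\tau_i$. If $\tau_i/r_i^2\to\infty$, the area bound gives
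$$F_{y_i,\tau_i}(M_{r_i})\le C'(r_i/\sqrt{\tau_i})^k\to0.$$
If $\tau_i/r_i^2$ is bounded, a subsequence of $\tau_i^{-1/2}(M_{r_i}-y_i)$ converges smoothly, with multiplicity one, to a round $S^k\times\mathbb R^{n-k}$, a hyperplane, or the empty set. By the area bound, the Gaussian areas converge too. This proves the claim.

Taking $P=S^{n-k}$ shows that the constants in Theorems A, B(a) and B(b) cannot be increased. Taking $k=1$ and $P=T^{n-1}\subset\mathbb R^n$ gives embedded tori $T^n$. These are aspherical and admit no metric of positive scalar curvature [GL1]. So the constant in B(c) is also sharp. ∎
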